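\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title{Polylogarithmic bounds for mapping lattice points onto a grid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the least number $\lambda_d(n)$ such that every set of $n^d$ points of $\Z^d$ has a $\lambda_d(n)$-Lipschitz bijection onto the grid $\{1,\dots,n\}^d$. Answering a question of Feige, Dymond, Kalu\v za and Kopeck\'a showed that $\lambda_d(n)$ is unbounded for $d\ge2$. Its rate of growth was left open, with no non-trivial bound in either direction. We show that the growth is polylogarithmic: for every $d\ge2$ there are $c,C>0$ such that $(\log n)^c\le\lambda_d(n)\le C(\log n)^{1/d}$ for all large $n$. We also show that a bounded Lipschitz constant suffices if a fixed fraction of the points, however small, may be discarded.
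\end{abstract}

\section{Introduction and statement of results}

Write $[n]:=\{1,\dots,n\}$. For a set $S\subseteq\Z^d$ of exactly $n^d$ points, let $\lambda(S)$ be the smallest Lipschitz constant of a bijection $f:S\to[n]^d$, with the Euclidean metric on both sides. Nothing is asked of $f^{-1}$. So $f$ may fold $S$ and close up its gaps, but it has to fill the grid exactly. We set
\[
\lambda_d(n):=\sup\{\lambda(S): S\subseteq\Z^d,\ |S|=n^d\}.
\]
Listing the points in order shows that $\lambda_1(n)\le1$. In every dimension $\lambda_d(n)\le\sqrt d\,n$, because this exceeds the diameter of the grid.

Feige asked whether $\lambda_2(n)$ is bounded, see~\cite{MN}. Dymond, Kalu\v za and Kopeck\'a~\cite{DKK} proved that $\lambda_d(n)$ is unbounded for every $d\ge2$. Their argument passes to a continuum limit and uses Baire category, and it gives no rate. The problem of how fast $\lambda_d(n)$ grows was taken up by Dymond~\cite{Dymond}, who noted that no non-trivial upper or lower bound was known. He obtained bounds of order $\log n$ for a \emph{random} subset of a box. We are not aware of any later progress on the worst case.

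Our first result replaces the linear upper bound by one that is smaller than $\log n$ and holds for all sets.

\begin{theorem}\label{thm:upper}
For every $d\ge2$ there is a $C=C(d)$ such that $\lambda_d(n)\le C(\log n)^{1/d}$ for all $n\ge2$.
\end{theorem}

Our second result shows that some power of $\log n$ is needed.

\begin{theorem}\label{thm:lower}
For every $d\ge2$ there is a $c=c(d)>0$ such that $\lambda_d(n)\ge(\log n)^c$ for all sufficiently large $n$.
\end{theorem}

Together they give
\[
\lambda_d(n)=(\log n)^{\Theta(1)}\qquad(d\ge2).
\]
We do not determine the exponent: the value of $c$ that our proof gives is much smaller than $1/d$. The last result shows that Feige's question has a positive answer once a few points may be ignored.

\begin{theorem}\label{thm:most}
For every $d\ge2$ there is a $C=C(d)$ such that the following holds for all $0<\eps<1$ and all $n$. Every $S\subseteq\Z^d$ with $|S|=n^d$ has a subset of at least $(1-\eps)n^d$ points that admits a $C\eps^{-2/d}$-Lipschitz injection into $[n]^d$.
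\end{theorem}

\medskip
\noindent{\bf Related work.}
Burago and Kleiner~\cite{BK} and McMullen~\cite{McMullen} constructed separated nets that are not bi-Lipschitz equivalent to $\Z^d$. They did so by finding bounded densities that are not Jacobians of bi-Lipschitz maps. Dymond and Kalu\v za~\cite{DK} strengthened this to homeomorphisms whose modulus of continuity is worse than Lipschitz by a small power of a logarithm. These results concern injective maps of $\R^d$. The Lipschitz extension of a bijection $S\to[n]^d$ need not be injective, which is the additional difficulty in Feige's problem.

For $n^d$ uniformly random points in $[0,n]^d$, the best matching to the grid moves some point by a distance of order $(\log n)^{3/4}$ if $d=2$ \cite{LS}, and of order $(\log n)^{1/d}$ if $d\ge3$ \cite{SY}. Bounds on the displacement give bounds on the Lipschitz constant for separated sets, but a general $S$ is nowhere near the grid. Bijections of small distortion between random point sets are the subject of the recent preprint~\cite{BBTZ}.

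\subsection{The structure of the paper.}

Section~\ref{sec:informal} outlines the arguments and says where their ingredients come from. Section~\ref{sec:prelim} states the results that we quote. Theorems~\ref{thm:upper}, \ref{thm:lower} and~\ref{thm:most} are proved in Sections~\ref{sec:upper}, \ref{sec:lower} and~\ref{sec:most}. Section~\ref{sec:discuss} contains some open problems.

\subsection{Informal description of the proofs.}\label{sec:informal}

{\bf Theorem~\ref{thm:upper}.}
Our argument resembles the way in which Acitores Montero, Irlbeck, M\"uller and Stehl\'ik~\cite{AIMS} make a hypersurface follow a Poisson process, an argument they trace back to~\cite{BBMS}. They go through a hierarchy of scales from coarse to fine. At each scale they deal with the defects of the random set by local perturbations, so gentle that the Lipschitz constant stays bounded after all scales have been treated.

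We also work from coarse to fine, for a map of a whole cube. A defect is now an imbalance between the two halves of a dyadic box. The perturbation that repairs it, and the way to compose such perturbations, are due to Rivi\`ere and Ye~\cite{RY}; Dymond~\cite{Dymond} applied them to random sets. The Lipschitz constant stays bounded if the imbalances have a small sum along every nested sequence of boxes.

For a general $S$ this fails, since there is no randomness to exploit. The new step is to create some. We dilate $S$ by a factor of order $L$ and wrap it around a torus of side $n$, in such a way that pieces of diameter about $n/L$ receive independent random shifts. Each piece then has density $O(L^{-d})$. A signed sum of imbalances is a singular integral of the density, so it exceeds a small constant with probability only $e^{-cL^d}$. This beats a union bound once $L^d\ge C\log n$. The wrapping alone gives Theorem~\ref{thm:most}.

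\medskip
\noindent{\bf Theorem~\ref{thm:lower}.}
We take a set of local density $1/2$ or $1$, in which small cubes of altered density are placed along horizontal lines at many scales. As in~\cite{DKK}, and following an idea of Bonk and Kleiner~\cite{BoK}, we look for a ball of the target over which the map splits into bi-Lipschitz sheets. We make this quantitative by counting the sheets of non-zero degree. The stretching argument of Burago and Kleiner~\cite{BK}, applied to all sheets at once, then yields a place where every sheet nearly commutes with a translation. There a cube of altered density in one sheet must be compensated by the other sheets. We rule this out by making the alterations at each scale sparse and all of the same sign.

\section{Notation and preliminaries}\label{sec:prelim}

Throughout, $d\ge2$ is fixed, and $c,C$ denote positive constants that depend only on $d$ and may change from line to line. We write $B(x,r)$ for an open ball, and $aB$ for the ball concentric with $B$ with $a$ times its radius. A \emph{grid cube of side $s$} is a set $s(k+[0,1)^d)$ with $k\in\Z^d$.

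\subsection{Ingredients from analysis}

\begin{lemma}[Rivi\`ere and Ye~\cite{RY}]\label{lem:RY}
For $|t|\le1/3$ there is a bi-Lipschitz homeomorphism $\Phi$ of $[0,1]^d$ that fixes the boundary pointwise, has Jacobian $1+t$ a.e.\ on $\{x_1<1/2\}$ and $1-t$ a.e.\ on $\{x_1>1/2\}$, and is such that $\Phi-\mathrm{id}$ is $C|t|$-Lipschitz.
\end{lemma}

Next is the Calder\'on--Zygmund theorem, with its dependence on $p$; see~\cite[Theorem 5.3.3]{Grafakos}.

\begin{lemma}\label{lem:CZ}
Suppose that $K\in L^1(\R^d)$ satisfies $|K(x)|\le A|x|^{-d}$, $|\widehat K|\le A$, and
\[
\int_{|x|\ge2|z|}|K(x-z)-K(x)|\,dx\le A\qquad\text{for all }z.
\]
Then $\|K*u\|_p\le CAp\|u\|_p$ for all $2\le p<\infty$ and $u\in L^p(\R^d)$.
\end{lemma}

We also need quantitative differentiation. The following is a special case of the main theorem of Hyt\"onen and Naor~\cite{HN}.

\begin{lemma}\label{lem:HN}
Let $F:B(x,r)\to\R^d$ be $1$-Lipschitz and $0<\eps\le1/2$. There are a ball $B(z,s)\subseteq B(x,r)$ with $s\ge\exp(-\eps^{-C})\,r$ and an affine map $A$ such that $|F-A|\le\eps s$ on $B(z,s)$.
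\end{lemma}

Finally we use Kirszbraun's extension theorem and the standard properties of the Brouwer degree $\deg(F,U,y)$. It is locally constant in $y\notin F(\partial U)$, additive in $U$, invariant under homotopies that keep the image of $\partial U$ away from $y$, and zero if $y\notin F(\overline U)$.

\subsection{From measures to injections}

\begin{lemma}\label{lem:round}
Let $S\subseteq\Z^d$ be finite and let $g:S\to\R^d$ be $\lambda$-Lipschitz. For $x\in S$ let $\mu_x$ be a measure of mass at most $1$, supported within distance $\lambda$ of $g(x)$. Suppose that $\sum_x\mu_x$ is at most Lebesgue measure on $[0,n]^d$. Then some subset of $S$ with at least $\sum_x\mu_x(\R^d)$ points has a $(3\lambda+2\sqrt d)$-Lipschitz injection into $[n]^d$.
\end{lemma}

\begin{proof}
The numbers $\mu_x(z-[0,1]^d)$, for $x\in S$ and $z\in[n]^d$, form a fractional matching of total weight $\sum_x\mu_x(\R^d)$. By K\H onig's theorem its support contains a matching of at least this size. If $x$ is matched to $f(x)$, then $|f(x)-g(x)|\le\lambda+\sqrt d$. The bound follows because distinct points of $S$ are at distance at least $1$.
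\end{proof}

\section{Proof of Theorem~\ref{thm:upper}.}\label{sec:upper}

Fix $S\subseteq\Z^d$ with $|S|=n^d$, and let $\T:=(\R/n\Z)^d$. Let $\tau:\T\to[0,n]^d$ apply $t\mapsto2\dist(t,n\Z)$ to each coordinate. This map is $2$-Lipschitz and carries Lebesgue measure to Lebesgue measure.

\subsection{Making the set random.}\label{sec:wrap}

Let $1\le L\le n$ and $L\le\ell\le2L$. Let $X_k$, $k\in\Z^d$, be the grid cubes of side $b:=n/L$, and put $\chi_k(x):=\max(0,1-\dist(x,X_k)/b)$. Take independent uniform points $\xi_k\in[0,n)^d$, and with $\kappa:=3^d\sqrt d$ define
\[
\widetilde\Theta(x):=2\kappa Lx+\sum_k\chi_k(x)\xi_k .
\]
At most $3^d$ of the $\chi_k$ are non-zero on each grid cube, so the sum is $\kappa L$-Lipschitz. Hence
\begin{equation}\label{eq:expand}
\kappa L|x-x'|\le|\widetilde\Theta(x)-\widetilde\Theta(x')|\le3\kappa L|x-x'| .
\end{equation}
Let $\Theta:\R^d\to\T$ be $\widetilde\Theta$ reduced modulo $n$. For $x\in S$ let $\nu_x$ be the image in $\T$ of the uniform probability measure on $\widetilde\Theta(x)+[0,\ell)^d$. Let $\rho$ be the density of $\sum_{x\in S}\nu_x$. Its average over $\T$ is $1$.

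Write the density of $\sum_{x\in S\cap X_k}\nu_x$ as $u_k(\cdot-\xi_k)$, so that $\rho=\sum_ku_k(\cdot-\xi_k)$. Put $w_k:=|S\cap X_k|/n^d$, so that $\sum_kw_k=1$. We split the indices $k$ into $2^d$ \emph{classes} according to their residue modulo $2$.

\begin{lemma}\label{lem:wrap}
The function $u_k$ is determined by the $\xi_{k'}$ with $k'$ outside the class of $k$. It has average $w_k$ over $\T$, and $0\le u_k\le CL^{-d}$.
\end{lemma}

\begin{proof}
On $X_k$ we have $\chi_k=1$, and $\chi_{k'}=0$ for every other $k'$ in the class of $k$. So on $X_k$ the map $\widetilde\Theta-\xi_k$ involves only the other classes. The average is $w_k$ by definition. By~\eqref{eq:expand}, the points $\widetilde\Theta(x)$ with $x\in S\cap X_k$ are $L$-separated and lie in a set of diameter at most $Cn$. Thus a point of $\T$ has at most $C$ lifts in the union of the cubes $\widetilde\Theta(x)+[0,\ell)^d$, and each lift lies in at most $C$ of these cubes.
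\end{proof}

\subsection{The imbalances are summable.}

We now take $L:=C_0(\log n)^{1/d}$, with $C_0=C_0(d)$ large. We may assume that $n$ is large, so that $L\le n$. Choose a multiple $m$ of $d$ such that $\ell:=n2^{-m/d}\in[L,2L)$. Let $\Q_0:=\{[0,n]^d\}$, and obtain $\Q_{j+1}$ by halving every box of $\Q_j$, cycling through the coordinate directions. The boxes of $\Q_j$ have sides comparable to $s_j:=n2^{-j/d}$, and those of $\Q_m$ are cubes of side $\ell$.

Write $\rho_Q$ for the average of $\rho$ over $Q$. A \emph{chain} is a sequence $Q_0\supset\dots\supset Q_m$ with $Q_j\in\Q_j$.

\begin{lemma}\label{lem:chain}
With positive probability, every chain satisfies
\begin{equation}\label{eq:chain}
\sum_{j<m}|\rho_{Q_{j+1}}-\rho_{Q_j}|\le1/4 .
\end{equation}
\end{lemma}

\begin{proof}
Fix a chain and signs $\sigma_j\in\{-1,1\}$, and put
\[
h_j:=\frac{1_{Q_{j+1}}}{|Q_{j+1}|}-\frac{1_{Q_j}}{|Q_j|},\qquad K:=\sum_{j<m}\sigma_jh_j .
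\]
The left side of~\eqref{eq:chain} is the maximum of $\int K\rho$ over the signs. There are $4^m\le n^{2d}$ choices of a chain and signs.

We check that a translate of $K$ satisfies the hypotheses of Lemma~\ref{lem:CZ} with $A\le C$. Move the origin into $Q_m$. Then $h_j$ is supported in $B(0,Cs_j)$, and
\[
|h_j|\le Cs_j^{-d},\qquad\int h_j=0,\qquad\|h_j(\cdot-z)-h_j\|_1\le C|z|/s_j .
\]
The first bound gives $|K(x)|\le C|x|^{-d}$. The second and third give $|\widehat h_j(\omega)|\le C\min(s_j|\omega|,1/(s_j|\omega|))$, so $|\widehat K|\le C$. Only those $j$ with $Cs_j\ge|z|$ contribute to the integral in Lemma~\ref{lem:CZ}, and their contributions $C|z|/s_j$ add up to at most $C$.

We have $\int K\rho=\sum_kY_k$, where $Y_k:=\int K(y)u_k(y-\xi_k)\,dy$. Fix a class and condition on the shifts of all other classes. By Lemma~\ref{lem:wrap}, the $Y_k$ of this class are then independent. They have mean zero since $\int K=0$. As a function of $\xi_k\in[0,n)^d$, the variable $Y_k$ is the convolution of $K$ with the reflection of the periodic function $u_k$, restricted to $[-n,n]^d$. So for integers $p\ge2$, Lemmas~\ref{lem:CZ} and~\ref{lem:wrap} give
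\[
\E|Y_k|^p\le(Cp)^p\,n^{-d}\int_{[-n,n]^d}u_k^p\le(Cp)^p\,2^d(CL^{-d})^{p-1}w_k\le p!\,\beta^{p-1}w_k ,
\]
where $\beta=CL^{-d}$. For $0\le\theta\le1/(2\beta)$ it follows that
\[
\E e^{\theta Y_k}\le1+\sum_{p\ge2}\theta^p\beta^{p-1}w_k\le\exp(2\theta^2\beta w_k).
\]
Take $t:=2^{-d-2}$ and $\theta:=t/(4\beta)$. By Markov's inequality, the sum of the $Y_k$ over the class exceeds $t$ with probability at most $\exp(-t^2/(8\beta))\le e^{-cL^d}$. Therefore~\eqref{eq:chain} fails for some chain with probability at most $2^dn^{2d}e^{-cL^d}$. This is less than $1$ if $C_0$ is large enough.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:upper}.}

Fix an outcome as in Lemma~\ref{lem:chain}. Then $3/4\le\rho_Q\le5/4$ for every box $Q$. Let $\rho_j$ be the function that equals $\rho_Q$ on each $Q\in\Q_j$.

Let $Q\in\Q_j$ have halves $Q',Q''\in\Q_{j+1}$. Then $\rho_{Q'}/\rho_Q=1+t$ and $\rho_{Q''}/\rho_Q=1-t$ with $|t|\le1/3$. Conjugating the map of Lemma~\ref{lem:RY} by an affine map of bounded distortion, we get a homeomorphism of $Q$ that fixes $\partial Q$ and has Jacobians $1+t$ on $Q'$ and $1-t$ on $Q''$. Its Lipschitz constant is at most $\exp(C|\rho_{Q'}-\rho_Q|)$, a quantity that does not depend on which half is called $Q'$. Together these maps form a homeomorphism $\Phi_j$ of $[0,n]^d$ that preserves each box of $\Q_j$ and carries the measure $\rho_{j+1}\,dy$ to $\rho_j\,dy$.

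Starting from the identity, we introduce these perturbations one scale at a time and arrive at
\[
\Phi:=\Phi_0\circ\Phi_1\circ\dots\circ\Phi_{m-1}.
\]
This map carries $\rho_m\,dy$ to Lebesgue measure. If $Q_0\supset\dots\supset Q_m$ is a chain, then $\Phi_{j+1}\circ\dots\circ\Phi_{m-1}$ maps $Q_m$ into $Q_j$. So by~\eqref{eq:chain} the Lipschitz constant of $\Phi$ on $Q_m$ is at most $e^{C/4}$. Since $\Phi$ is continuous and fixes the boundary of $[0,n]^d$, it defines a $C$-Lipschitz map of $\T$.

Let $g:=\tau\circ\Phi\circ\Theta$, which is $CL$-Lipschitz. For $x\in S$, spread the mass that $\nu_x$ gives to each cube of $\Q_m$ uniformly over that cube, and let $\mu_x$ be the image of the result under $\tau\circ\Phi$. Then $\mu_x$ is a probability measure supported within distance $CL$ of $g(x)$, and $\sum_x\mu_x$ is Lebesgue measure on $[0,n]^d$. Lemma~\ref{lem:round} provides a $CL$-Lipschitz bijection $S\to[n]^d$. \qed

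\section{Proof of Theorem~\ref{thm:lower}.}\label{sec:lower}

Let $L$ be a large even integer. We fix parameters
\[
L\ll\Lambda\ll T\ll M\ll D\ll W\ll I\ll N,
\]
where $X\ll Y$ means that $Y=X^b$ for a sufficiently large integer $b$ depending only on $d$. Set
\[
J:=2\Lambda I,\qquad r_j:=N^{4(J+1-j)}\quad(0\le j\le J).
\]

\begin{proposition}\label{prop:lower}
If $n\ge Nr_0$, then $\lambda_d(n)>L$.
\end{proposition}

Since $\log(Nr_0)=(4J+5)\log N\le L^C$, Theorem~\ref{thm:lower} follows by taking for $L$ the largest even integer below $(\log n)^{1/C}$. The rest of the section proves the proposition.

\subsection{The set.}

For $1\le j\le J$ put
\[
\Gamma_j:=Mr_j\Z\times(Nr_j\Z)^{d-1},\qquad E_j:=\Gamma_j+[0,r_j)^d .
\]
Let $a_j:=1/2$ for odd $j$ and $a_j:=1$ for even $j$. We define new densities on $\R^d$, unrelated to those of Section~\ref{sec:upper}. Let $\rho_0:=1$, and let $\rho_j$ equal $a_j$ on $E_j$ and $\rho_{j-1}$ elsewhere. Then $\rho_j$ is constant on grid cubes of side $r_j$. The set $E_j$ fills a fraction at most $1/N$ of every grid cube of side $Nr_j$. Hence
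\begin{equation}\label{eq:finer}
\rho_J=\rho_j\text{ on all but a fraction $J/N$ of each grid cube of side $r_j$.}
\end{equation}

Let $\mathcal Z$ consist of the $x\in\Z^d$ such that $\rho_J(x)=1$ or $x_1$ is even. Every grid cube of side $2$ contains exactly as many points of $\mathcal Z$ as the integral of $\rho_J$ over it. Let $S$ consist of the first $n^d$ points of $\mathcal Z\cap([0,\infty)\times[0,n-1]^{d-1})$ in lexicographic order, and let $\Omega$ be the smallest axis-parallel box containing $S$. Its sides have lengths between $n-1$ and $2n$, and $S$ agrees with $\mathcal Z$ in its interior.

Suppose that $f:S\to[n]^d$ is an $L$-Lipschitz bijection. Extend it to an $L$-Lipschitz map $F:\R^d\to\R^d$. The boundary $\partial\Omega$ is covered by $C(n/r_0)^{d-1}$ balls of radius $r_0$. So the $2r_0$-neighbourhood of $F(\partial\Omega)$ has volume at most $CL^dr_0n^{d-1}\le CL^dn^d/N$. We can therefore fix a ball $B_0$ of radius $r_0$ such that $2B_0$ lies in $[1,n]^d$ and misses $F(\partial\Omega)$.

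\subsection{Splitting the map into sheets.}

A \emph{sheet} over a ball $B\subseteq B_0$ is a connected component $U$ of $\Omega\cap F^{-1}(B)$. It is open, its closure lies in the interior of $\Omega$, and $F(\partial U)\subseteq\partial B$. So $\deg(F,U,y)$ is the same for all $y\in B$. We call $U$ \emph{essential} if this degree is not zero, in which case $F(U)=B$.

\begin{lemma}\label{lem:sheets}
Let $B=B(y,r)\subseteq B_0$ with $r\ge N$.
\begin{enumerate}
\item There are fewer than $\Lambda$ essential sheets over $B$, and every sheet over $B$ has diameter at most $\Lambda r/2$.
\item If $B'\subseteq B$ is a ball, every essential sheet over $B$ contains an essential sheet over $B'$.
\item Let $r\ge N^{4I+1}$. If a sheet $U$ over $B$ contains a point $x$ with $|F(x)-y|\le r/2$, then $U$ contains an essential sheet over some ball $B'\subseteq B$ of radius at least $N^{-4I}r$.
\end{enumerate}
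\end{lemma}

\begin{proof}
(i) Consider an $(r/L)$-separated subset of $\Omega\cap F^{-1}(B)$. The balls of radius $r/(2L)$ around its points are disjoint and are mapped into $2B$. In particular they miss $\partial\Omega$, so each contains at least $c(r/L)^d$ points of $S$. As $f$ is injective and $2B$ contains at most $Cr^d$ lattice points, the subset has at most $CL^d$ elements. A connected set with no larger $(r/L)$-separated subset has diameter at most $CL^{d-1}r$. Each essential sheet contains a preimage $x$ of $y$, and hence the ball $B(x,r/L)$. Such preimages in different sheets are $(r/L)$-separated, which bounds the number of essential sheets.

(ii) This is additivity of the degree.

(iii) We have $B(x,r/(2L))\subseteq U$. Apply Lemma~\ref{lem:HN} to $F/L$ on this ball with $\eps=1/(\Lambda L)$. We get a ball $B(z,s)\subseteq B(x,r/(2L))$ and an affine map $A$ with $|F-A|\le s/\Lambda$ on $B(z,s)$. Since $I\gg\Lambda$, we have $s/\Lambda\ge N^{-4I}r\ge N$.

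Let $\sigma$ be the least singular value of the linear part of $A$. The image $F(B(z,s))$ lies in a ball of radius $Ls$ and in a slab of width $2(\sigma+1/\Lambda)s$. It contains at least $cs^d$ lattice points. Thus $L^{d-1}(\sigma+1/\Lambda)\ge c$, and so $\sigma\ge4/\Lambda$. On $\partial B(z,s)$, every convex combination of $F$ and $A$ is therefore at distance at least $2s/\Lambda$ from $F(z)$. Hence $\deg(F,B(z,s),F(z))=\pm1$, and $F(\partial B(z,s))$ misses $B':=B(F(z),s/\Lambda)$. By additivity, $B(z,s)$ contains an essential sheet over $B'$. Finally $|F(z)-y|\le r-Ls$, so $B'\subseteq B$.
\end{proof}

\begin{lemma}\label{lem:split}
There are an integer $0\le i<\Lambda$, a ball $B\subseteq B_0$ of radius $r_{2iI}$, and essential sheets $U_1,\dots,U_k$ over $B$ with $1\le k<\Lambda$, such that $\Omega\cap F^{-1}(\frac12B)\subseteq U_1\cup\dots\cup U_k$ and, with $r_*:=r_{(2i+1)I}$,
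\begin{equation}\label{eq:colip}
|x-x'|\le\Lambda\max\bigl(|F(x)-F(x')|,\,r_*\bigr)
\end{equation}
whenever $x,x'$ lie in the same $U_l$ and $F(x),F(x')\in\frac18B$.
\end{lemma}

\begin{proof}
For $0\le i\le\Lambda$, let $k_i$ be the largest number of essential sheets over a ball in $B_0$ of radius at least $r_{2iI}$. This sequence is non-decreasing and less than $\Lambda$, so $k_i=k_{i+1}=:k$ for some $i<\Lambda$. By Lemma~\ref{lem:sheets}(ii), there is a ball $B$ of radius exactly $r_{2iI}$ with $k$ essential sheets $U_1,\dots,U_k$. Moreover, every ball in $B$ of radius at least $r_{2(i+1)I}=N^{-4I}r_*$ has exactly $k$ essential sheets, one in each $U_l$.

Let $B(y,r)\subseteq B$ with $r\ge r_*$. We claim that every sheet $U$ over $B(y,r)$ containing a point $x$ with $|F(x)-y|\le r/2$ is essential. If not, take $B'$ from Lemma~\ref{lem:sheets}(iii). There is an essential sheet over $B'$ inside $U$, and one inside each of the $k$ essential sheets over $B(y,r)$. This contradicts $k_{i+1}=k$.

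Applied to $B$ itself, the claim shows that the $U_l$ cover $\Omega\cap F^{-1}(\frac12B)$. This set is non-empty because $f$ is onto, so $k\ge1$. For~\eqref{eq:colip}, apply the claim with $y=F(x)$ and $r=2\max(|F(x)-F(x')|,r_*)$. Both $x$ and $x'$ lie in essential sheets over $B(y,r)$ that are contained in $U_l$. There is only one such sheet, and its diameter is at most $\Lambda r/2$.
\end{proof}

Choose right inverses $g_l:B\to U_l$ of $F$; they need not be continuous. Let $V$ be the closure of the grid cube of side $r_{2iI+1}$ that contains the image under $g_1$ of the centre of $B$. Then $F(V)\subseteq\frac1{16}B$, and $V\subseteq U_1$ because $V$ is connected. For $x\in V$ put
\[
h_1(x):=x,\qquad h_l(x):=g_l(F(x))\quad(2\le l\le k),\qquad H:=(F,h_1,\dots,h_k).
\]
Thus $h_l(x)\in U_l$ and $F(h_l(x))=F(x)$. We give $\R^{d(k+1)}$ the Euclidean norm. By~\eqref{eq:colip}, for all $x,x'\in V$ and all $l$,
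\begin{align}
|H(x)-H(x')|&\le\Lambda^2\max(|x-x'|,\,r_*),\label{eq:Hup}\\
|x-x'|&\le\Lambda^2\max(|h_l(x)-h_l(x')|,\,r_*).\label{eq:Hlow}
\end{align}

\subsection{A place where all sheets commute with a translation.}

Let $e_1$ be the first coordinate vector.

\begin{lemma}\label{lem:place}
There are an index $q\ge1$ with $r:=r_q\ge N^4r_*$, a point $p\in\Gamma_q$ with $B(p,2Mr)\subseteq V$, and a vector $v\in\R^{d(k+1)}$, such that:
\begin{enumerate}
\item $|H(x+tre_1)-H(x)-trv|\le r/D$ for all $x\in B(p,Mr/2)$ and $t\in\{0,\dots,T\}$;
\item for each $l$, the function $\rho_{q-1}$ takes a constant value $b_l$ on $B(h_l(p),Nr)$;
\item $b_1\ne a_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta:=1/W$. For $2iI<j<(2i+1)I$ let
\[
\sigma_j:=\sup\{|H(x+r_je_1)-H(x)|/r_j:\ x,\,x+r_je_1\in V\}.
\]
As $r_{j+1}$ divides $r_j$, the sequence $\sigma_j$ is non-decreasing. It is at most $\Lambda^2$ by~\eqref{eq:Hup}. Since $I\gg W$, there is a $j$ such that $j$ and $j+2$ are in this range and $\sigma_{j+2}\le\sigma_j+\eta$. Choose $x^*$ with $x^*,x^*+r_je_1\in V$ such that
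\[
v:=\bigl(H(x^*+r_je_1)-H(x^*)\bigr)/r_j
\]
has $|v|\ge\sigma_j-\eta$. Let $P\subseteq V$ be a row, in direction $e_1$, of $N$ grid cubes of side $r_j/N$, whose two ends are within distance $Cr_j/N$ of $x^*$ and $x^*+r_je_1$.

\emph{Choice of $q$, and property (iii).} The row $P$ meets at most two grid cubes of side $r_j$. So $\rho_j$ takes a constant value $a$ on a sub-row making up at least half of $P$. Choose $q\in\{j+1,j+2\}$ with $a_q\ne a$, and put $r:=r_q$. Even if $q=j+2$, the function $\rho_{q-1}$ differs from $\rho_j$ on at most a fraction $1/N$ of this sub-row. Now $P$ is a union of grid cubes of side $N^3r$, which we call \emph{blocks}. The function $\rho_{q-1}$ is constant on each block, and each block contains $N^{2d+1}/M$ points of $\Gamma_q$. Hence at least $2/5$ of the points $p\in\Gamma_q\cap P$ have $\rho_{q-1}(p)=a\ne a_q$.

All but a fraction $C/N^2$ of the points of $\Gamma_q\cap P$ are at distance at least $2Mr$ from $\partial P$. Call these points \emph{inner}. It remains to show that each of (i) and (ii) excludes at most a tenth of $\Gamma_q\cap P$ among the inner points.

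\emph{Property (i).} Consider a maximal progression in $P$ with step $re_1$, and the increments $w=(H(x+re_1)-H(x))/r$ along it. Each has $|w|\le\sigma_q\le|v|+2\eta$. By~\eqref{eq:Hup} their average is within $C\Lambda^2/N\le\eta$ of $v$. So the average of $|w-v|^2$ is at most
\[
(|v|+2\eta)^2-2|v|(|v|-\eta)+|v|^2\le7\Lambda^2\eta .
\]
Call a step \emph{bad} if $|w-v|>D^{-2}$. At most a fraction $7\Lambda^2D^4\eta$ of the steps of the progression are bad.

Fix $z\in(r/D^2)\Z^d$ with $|z|\le Mr$. As $p$ runs over the inner points on one line in direction $e_1$, the points $p+z$ lie in one such progression, $M$ steps apart. So the step starting at $p+z$ is bad for at most a fraction $7M\Lambda^2D^4\eta$ of $\Gamma_q\cap P$. There are at most $C(MD^2)^d$ choices of $z$, and $W\gg D$. After excluding at most a tenth of $\Gamma_q\cap P$, none of these steps is bad.

Let $p$ be a remaining inner point and $x\in B(p,Mr/2)$. Replace $x$ by a nearest point $p+z$, use~\eqref{eq:Hup} at both ends, and add up $t$ steps. The left side in (i) is then at most $(C\Lambda^2+T)r/D^2\le r/D$.

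\emph{Property (ii).} This holds unless some $h_l(p)$ is within distance $Nr$ of one of the hyperplanes bounding the grid cubes of side $r_{q-1}=N^4r$. Fix $l$ and a block $X$. By~\eqref{eq:Hup}, the set $h_l(X)$ has diameter at most $C\Lambda^2N^3r$, so it comes this close to at most $2d$ of the hyperplanes. Its part within distance $Nr$ of them can be covered by $C(\Lambda^2N^2)^{d-1}$ balls of radius $Nr$. By~\eqref{eq:Hlow}, each such ball contains the images of at most $C\Lambda^{2d}N/M$ points of $\Gamma_q$. Summing over $l$, we exclude at most a fraction $C\Lambda^{4d+1}/N^2<1/10$ of the points of $\Gamma_q$ in $X$.
\end{proof}

\subsection{Finishing the proof of Proposition~\ref{prop:lower}.}

Take $q,r,p$ and $v=(v_0,v_1,\dots,v_k)$ from Lemma~\ref{lem:place}, where $v_l\in\R^d$. Let $x_0$ be the centre of the cube $p+[0,r)^d$. For $t\in\{0,\dots,T\}$ put $x_t:=x_0+tre_1$ and $y_t:=F(x_t)$. Define
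\[
\varphi(y):=\max(0,1-|y|/r),\qquad\psi_{l,t}(x):=\varphi(F(x)-y_t)\,1_{U_l}(x).
\]
The function $\psi_{l,t}$ vanishes near $\partial U_l$, so it is $(L/r)$-Lipschitz on $\R^d$. By~\eqref{eq:colip} it is supported within distance $\Lambda r$ of $h_l(x_t)$. By~\eqref{eq:Hup} this support lies in
\[
O_l:=B(h_l(p),\Lambda^3Tr)\subseteq B(h_l(p),Nr).
\]
We make three observations.

\medskip
\emph{The total mass hardly depends on $t$.} The $U_l$ cover $\Omega\cap F^{-1}(\frac12B)$, and $f$ is a bijection. Hence
\[
\sum_l\sum_{x\in\mathcal Z}\psi_{l,t}(x)=\sum_{z\in\Z^d}\varphi(z-y_t)=\int\varphi+O(r^{d-1}).
\]
Replacing the inner sum on the left by $\int\psi_{l,t}\rho_J$ costs at most $C(L/r)(\Lambda r)^d$ for each $l$. Replacing $\rho_J$ by $\rho_q$ costs at most $C(J/N)(\Lambda r)^d$, by~\eqref{eq:finer}. As $r\ge N$, the errors add up to at most $r^d/D$. On $O_l$ we have $\rho_q=b_l+(a_q-b_l)1_{E_q}$. Therefore
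\begin{equation}\label{eq:mass}
\left|\,\sum_lb_l\int\psi_{l,t}+\sum_l(a_q-b_l)\int_{E_q}\psi_{l,t}-\int\varphi\,\right|\le\frac{r^d}D .
\end{equation}

\emph{The first sum in~\eqref{eq:mass} hardly depends on $t$.} Suppose that $\psi_{l,0}(x')>0$, and put $x:=g_1(F(x'))$. By~\eqref{eq:colip} we have $|x-x_0|\le\Lambda r$ and $|h_l(x)-x'|\le\Lambda r_*\le r/D$. Lemma~\ref{lem:place}(i) now shows that $x'+trv_l$ is within $2r/D$ of $h_l(x+tre_1)$. In particular it lies in $U_l$, and its image is within $2Lr/D$ of $F(x+tre_1)$. Also $F(x+tre_1)-y_t$ is within $2r/D$ of $F(x)-y_0=F(x')-y_0$. It follows that
\[
\psi_{l,t}(x'+trv_l)\ge\psi_{l,0}(x')-4L/D .
\]
We integrate this over the set where $\psi_{l,0}>0$. The same argument applies with $0$ and $t$ interchanged and the translations reversed. Together these give
\begin{equation}\label{eq:transl}
\left|\int\psi_{l,t}-\int\psi_{l,0}\right|\le C(L/D)(\Lambda r)^d .
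\end{equation}

\emph{The second sum in~\eqref{eq:mass} does depend on $t$.} Since $a_q$ is the largest or the smallest value of the density, the non-zero numbers $a_q-b_l$ all have the same sign. Moreover $|a_q-b_1|=1/2$. The ball $B(x_0,r/(2L))$ lies in $E_q$, and $\psi_{1,0}\ge1/2$ on it. So for $t=0$ the second sum has absolute value at least $c(r/L)^d$.

On the other hand, $O_l$ meets at most one cube of $E_q$, because $M\gg T$. If the supports of $\psi_{l,t}$ and $\psi_{l,t'}$ both meet this cube, then $|h_l(x_t)-h_l(x_{t'})|\le3\Lambda r$, and~\eqref{eq:Hlow} gives $|t-t'|\le3\Lambda^3$. As $k(3\Lambda^3+1)<T$, there is a $t$ for which no $\psi_{l,t}$ has support meeting $E_q$. For this $t$ the second sum is zero.

\medskip
Comparing~\eqref{eq:mass} for this $t$ and for $0$, and using~\eqref{eq:transl}, we obtain
\[
c(r/L)^d\le C\Lambda^{d+2}r^d/D .
\]
This is false because $D\gg\Lambda$. So $S$ has no $L$-Lipschitz bijection onto $[n]^d$. \qed

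\section{Proof of Theorem~\ref{thm:most}.}\label{sec:most}

Put $L:=C_1\eps^{-2/d}$ with $C_1=C_1(d)$ large. If $L>n$, any bijection will do. Otherwise we use the construction of Section~\ref{sec:wrap} with $\ell=L$.

Fix $y\in\T$ and a class, and condition on the shifts of the other classes. By Lemma~\ref{lem:wrap}, the variables $u_k(y-\xi_k)$ of this class are independent, with means $w_k$ and variances at most $CL^{-d}w_k$. Summing over the classes gives $\E|\rho(y)-1|\le CL^{-d/2}\le\eps$. So for some outcome $\int_\T|\rho-1|\le\eps n^d$.

Let $\mu_x$ be the image under $\tau$ of the measure $\min(1,1/\rho)\,\nu_x$. Then $\sum_x\mu_x$ is at most Lebesgue measure on $[0,n]^d$, and its mass is $\int_\T\min(\rho,1)\ge(1-\eps)n^d$. Lemma~\ref{lem:round}, with $g=\tau\circ\Theta$ and $\lambda=CL$, completes the proof. \qed

\section{Discussion and suggestions for further work.}\label{sec:discuss}

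The main question left open is the exponent.

\begin{problem}
Does $\log\lambda_d(n)/\log\log n$ converge, and if so, is the limit $1/d$?
\end{problem}

In our upper bound the exponent $1/d$ comes from a union bound over all chains. It might be lowered by treating the rare chains with a large sum separately.

The sets in Section~\ref{sec:lower} are built so that an altered cube in one sheet can never be compensated in another. A random set offers many local patterns to choose from, and a map could try to lay each defect over a complementary one. This suggests that the logarithm disappears for random sets, as it does in the colouring problem of~\cite{AIMS}.

\begin{conjecture}
For every $d\ge2$ there is a $C$ such that a uniformly random subset $S\subseteq[2n]^d$ of size $n^d$ satisfies $\lambda(S)\le C$ with probability tending to $1$.
\end{conjecture}

Finally, taking $\eps<n^{-d}$ and using Theorem~\ref{thm:lower} shows that the constant in Theorem~\ref{thm:most} must grow at least like a power of $\log(1/\eps)$. We do not know whether $C\eps^{-2/d}$ can be replaced by such a power.

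\end{document}
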